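\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Eff}{\overline{\mathrm{Eff}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\DeclareMathOperator{\ord}{ord}

\makeatletter
\@namedef{subjclassname@2020}{\textup{MSC2020}}
\makeatother

\begin{document}

\title{$\overline{\mathcal{M}}_{0,7}$ is not a Mori dream space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14H10, 14E30 (primary), 14E07, 14C20, 14J28 (secondary)}
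\keywords{Moduli of pointed rational curves, Mori dream spaces, extremal divisors, pseudo-automorphisms, K3 surfaces}

\begin{abstract}
On the moduli space of stable rational curves with seven marked points, we construct a birational automorphism of infinite order which is an isomorphism in codimension one. It follows that this space is not a Mori dream space, settling the remaining case of a question of Hu and Keel. For every $n\geq 7$, we obtain infinitely many rigid and extremal prime divisors on $\overline{\mathcal{M}}_{0,n}$. Over the complex numbers, we also show that $\overline{\mathcal{M}}_{0,7}$ is birational to a cyclic quotient of the Hilbert square of a K3 surface, and that its pseudo-effective cone has uncountably many extremal rays.
\end{abstract}

\maketitle

\section{Introduction}

Using the group law on a pencil of plane cubics, we produce new birational symmetries of a moduli space of pointed rational curves. We work over an algebraically closed field $k$ of characteristic different from $2$. Let $\Mb_{0,n}$ be the moduli space of stable $n$-pointed curves of genus zero, a smooth projective variety of dimension $n-3$. Hu and Keel \cite{HK} asked whether $\Mb_{0,n}$ is a \textit{Mori dream space}, that is, whether its Cox ring is finitely generated.

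In characteristic zero, the answer is positive for $n\leq 6$, see \cite{Cas}. It was shown to be negative for $n\geq 134$ by Castravet and Tevelev \cite{CT15}, then for $n\geq 13$ in \cite{GK}, and for $n\geq 10$ in \cite{HKL}. The cone $\Eff(\Mb_{0,n})$ of pseudo-effective divisor classes is not even polyhedral for $n\geq 10$ by \cite{CLTU}, where positive characteristic is treated as well, and Mullane \cite{Mul} extended this to $n\geq 8$ in characteristic zero. To our knowledge, both finite generation and polyhedrality have remained open for $n=7$.

Our approach to this case is through \textit{pseudo-automorphisms}, that is, birational automorphisms which are isomorphisms in codimension one. Over $\CC$, the regular automorphisms of $\Mb_{0,7}$ are just the permutations of the marked points \cite{BM}. By contrast, we prove:

\begin{thm}\label{thm:psaut}
The space $\Mb_{0,7}$ admits a pseudo-automorphism of infinite order.
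\end{thm}

Extremal divisors on $\Mb_{0,n}$ outside of the boundary were first found by Keel and Vermeire \cite{Ver}, and many more are constructed in \cite{CT13,Opi,DGJ,DJ}. In genus one, Chen and Coskun \cite{CC} found infinitely many extremal divisors on $\Mb_{1,n}$ for each $n\geq 3$. Applying the iterates of the map from Theorem \ref{thm:psaut} to the boundary, we reach the same conclusion in genus zero:

\begin{thm}\label{thm:extremal}
For each $n\geq 7$, the space $\Mb_{0,n}$ contains infinitely many rigid prime divisors spanning pairwise distinct extremal rays of $\Eff(\Mb_{0,n})$.
\end{thm}

Here a prime divisor $D$ is \textit{rigid} if, for all $m\geq 1$, the only effective divisor numerically equivalent to $mD$ is $mD$ itself. The pseudo-effective cone of a Mori dream space is rational polyhedral \cite{HK}. Hence Theorem \ref{thm:extremal} completes the answer to the question of Hu and Keel:

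\begin{cor}\label{cor:mds}
For $n\geq 7$, the cone $\Eff(\Mb_{0,n})$ is not polyhedral, and the Cox ring of $\Mb_{0,n}$ is not finitely generated. In particular, over $\CC$ the space $\Mb_{0,n}$ is a Mori dream space if and only if $n\leq 6$.
\end{cor}

The symmetries in Theorem \ref{thm:psaut} are explained by a K3 surface. For $k=\CC$, let $X$ be the minimal resolution of the cyclic triple cover of $\PP^1\times\PP^1$ given by
\begin{equation}\label{eq:K3}
z^3=u(u-1)\,v(v-1).
\end{equation}
This is the K3 surface of Picard number $20$ and discriminant $3$ studied by Shioda and Inose \cite{SI} and by Vinberg \cite{Vin}. The covering group $\boldsymbol{\mu}_3$ acts on $X$, and thus on the hyperk\"ahler fourfold $X^{[2]}$ parametrizing subschemes of length two.

\begin{thm}\label{thm:K3}
Over $\CC$, there is a birational map
\[
\Mb_{0,7}\dashrightarrow X^{[2]}/\boldsymbol{\mu}_3
\]
whose inverse contracts no divisor.
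\end{thm}

This allows one to project the pseudo-effective cone of $\Mb_{0,n}$ onto that of $X$, with the following consequence:

\begin{cor}\label{cor:uncountable}
Over $\CC$, the cone $\Eff(\Mb_{0,n})$ has uncountably many extremal rays for each $n\geq 7$. In particular, the cone of effective $\RR$-divisor classes on $\Mb_{0,n}$ is not closed.
\end{cor}

The proofs are organized around a rational tricanonical form $\Omega$ on $\Mb_{0,7}$ with simple poles and no zeros. In \S\ref{sec:background}, we recall why a birational automorphism preserving $\Omega$ is a pseudo-automorphism. In \S\ref{sec:pencil}, we exhibit a birational automorphism of infinite order of $\PP^1\times\PP^1$ which preserves a tricanonical form $\sigma$. The central step is Proposition \ref{prop:forms}: a double cover of $\Mb_{0,7}$ is birational to a triple cover of $(\PP^1\times\PP^1)^2$, in such a way that $\Omega$ corresponds to the product of two copies of $\sigma$. This transfers the symmetries of $\sigma$ to $\Mb_{0,7}$. We then prove Theorem \ref{thm:extremal} in \S\ref{sec:extremal}, and Theorem \ref{thm:K3} and Corollary \ref{cor:uncountable} in \S\ref{sec:K3}.

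Two questions are left open. The argument in \S\ref{sec:pencil} fails in characteristic $2$, and we do not know whether $\Mb_{0,7}$ is a Mori dream space there. Also, the cone conjecture for Calabi--Yau pairs \cite{Tot} predicts that the pseudo-automorphisms of $\Mb_{0,7}$ act on its effective movable cone with a rational polyhedral fundamental domain. We do not prove this here.

\section{Background on the tricanonical form}\label{sec:background}

This section collects the facts on $\Mb_{0,7}$ used in \S\S\ref{sec:cover}--\ref{sec:K3}. Write a point of $\M_{0,7}$ as $(0,1,\infty,b_1,b_2,b_3,c)$, and set
\begin{gather*}
f(x):=x(x-1),\qquad B(x):=(x-b_1)(x-b_2)(x-b_3),\\
V:=(b_1-b_2)(b_1-b_3)(b_2-b_3),\qquad db:=db_1\wedge db_2\wedge db_3 .
\end{gather*}
Consider the rational tricanonical form
\begin{equation}\label{eq:Omega}
\Omega:=\frac{(db\wedge dc)^{\otimes 3}}{V\,B(c)\,f(b_1)f(b_2)f(b_3)f(c)} .
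\end{equation}

To compute its divisor, we use Kapranov's description of $\Mb_{0,7}$ \cite{Kap}. Identify $\PP^4$ with the space of six-tuples $(x_1,\dots,x_6)$ of points of $\mathbb{A}^1$, not all equal, modulo affine transformations. Then $(b_1,b_2,b_3,c)$ are coordinates on the chart $x_1\neq x_2$. For $I\subset\{1,\dots,6\}$ with $2\leq |I|\leq 5$, let $\Lambda_I\subset\PP^4$ be the linear subspace of codimension $|I|-1$ where the points indexed by $I$ coincide. The space $\Mb_{0,7}$ is obtained from $\PP^4$ by blowing up the proper transforms of the $\Lambda_I$ in order of increasing dimension. Its boundary is a simple normal crossing divisor with one component $\delta_I$ for each $\Lambda_I$.

On $\PP^4$, the form $\Omega$ has simple poles along the fifteen hyperplanes $\Lambda_{\{i,j\}}$, and no other zeros or poles. Its order along $\delta_I$ is therefore
\[
3\,(|I|-2)-\binom{|I|}{2}=
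\begin{cases}
-1 & \text{for } |I|\in\{2,5\},\\
\phantom{-}0 & \text{for } |I|\in\{3,4\}.
\end{cases}
\]
Letting $\Delta_2$ be the sum of the $\delta_I$ with $|I|\in\{2,5\}$, we get
\begin{equation}\label{eq:divOmega}
\mathrm{div}(\Omega)=-\Delta_2 .
\end{equation}
This recovers the known relation $K_{\Mb_{0,7}}\equiv-\frac13\Delta_2$, see \cite{KM,Moo}. The remaining boundary divisors are isomorphic to $\Mb_{0,4}\times\Mb_{0,5}$, and form one orbit under permutations of the marked points.

The pair $(\Mb_{0,7},\frac13\Delta_2)$ is a terminal Calabi--Yau pair. The next lemma is a standard property of such pairs; we give the proof to make clear that it holds in our generality.

\begin{lemma}\label{lem:terminal}
Let $E$ be a prime divisor on a normal variety birational to $\Mb_{0,7}$. The center of $E$ on $\Mb_{0,7}$ is a divisor if and only if $\ord_E\Omega\leq 0$. Consequently, every birational automorphism of $\Mb_{0,7}$ preserving $\Omega$ is a pseudo-automorphism, and permutes the components of $\Delta_2$.
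\end{lemma}

\begin{proof}
If the center is a divisor, then $\ord_E\Omega\leq 0$ by \eqref{eq:divOmega}. Suppose that the center has codimension $m\geq 2$. Near its generic point, choose \'etale coordinates $t_1,\dots,t_4$ such that the center is defined by $t_1=\dots=t_m=0$, and $\Delta_2$ is contained in $\{t_1\cdots t_m=0\}$. Set $e:=\ord_E(t_1\cdots t_m)\geq m$. The forms $dt_i/t_i$ have at worst logarithmic poles along $E$, so
\[
\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_m}{t_m}\wedge dt_{m+1}\wedge\dots\wedge dt_4
\]
has at worst a simple pole along $E$. It follows that
\[
\ord_E\Omega\geq 3(e-1)-e=2e-3>0 .
\]
Thus $\Omega$ singles out the prime divisors of $\Mb_{0,7}$ among all divisorial valuations of its function field. A birational automorphism preserving $\Omega$ permutes these prime divisors, and preserves the order of $\Omega$ along each.
\end{proof}

\section{A pencil of plane cubics}\label{sec:pencil}

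On $\PP^1\times\PP^1$ with coordinates $(u,v)$, define
\[
h:=f(u)f(v),\qquad
\sigma:=\frac{(du\wedge dv)^{\otimes 3}}{h^2},\qquad
\lambda:=\frac{h}{(u-v)^3}.
\]
The goal of this section is:

\begin{proposition}\label{prop:tau}
There exists a birational automorphism $\tau$ of $\PP^1\times\PP^1$ of infinite order such that $\tau^*\lambda=\lambda$ and $\tau^*\sigma=\sigma$.
\end{proposition}

Over $\CC$, it is classical that the surface \eqref{eq:K3} has infinitely many automorphisms \cite{SI,Vin}. We give a direct construction of $\tau$ over $k$. As is customary for Calabi--Yau varieties and pairs \cite{Kaw,Tot}, it is a translation along the fibers of a genus-one fibration.

\subsection{A change of coordinates}
The functions
\[
r:=\frac{v}{u},\qquad s:=\frac{1-v}{1-u}
\]
generate $k(u,v)$, since $u=(1-s)/(r-s)$. Set $q:=(r-s)(r-1)(s-1)$. One computes
\[
rs=\frac{f(v)}{f(u)},\qquad q=\frac{(u-v)^3}{f(u)^2},\qquad
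dr\wedge ds=\frac{v-u}{f(u)^2}\,du\wedge dv,
\]
and therefore
\begin{equation}\label{eq:rs}
\frac{dr\wedge ds}{q}=-\frac{du\wedge dv}{(u-v)^2},\qquad
\lambda=\frac{rs}{q},\qquad
\sigma=-\frac{1}{\lambda^2}\left(\frac{dr\wedge ds}{q}\right)^{\otimes 3}.
\end{equation}
In the homogeneous coordinates $(x:y:z)=(r:s:1)$, the fibers of $\lambda$ are the cubics
\[
\Gamma_\lambda:\quad xyz=\lambda\,(x-y)(x-z)(y-z).
\]
The members $\Gamma_0$ and $\Gamma_\infty$ consist of three lines each, and we call these six lines \textit{special}. The base points of the pencil are
\begin{align*}
P_1&=(1:0:0), & P_2&=(0:1:0), & P_3&=(0:0:1),\\
Q_1&=(0:1:1), & Q_2&=(1:0:1), & Q_3&=(1:1:0).
\end{align*}

\subsection{The members of the pencil}

\begin{lemma}\label{lem:members}
The cubic $\Gamma_\lambda$ is smooth for all but finitely many $\lambda$. It is reduced and irreducible for all $\lambda\neq 0,\infty$.
\end{lemma}

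\begin{proof}
Let $\lambda\neq0,\infty$. Then $\Gamma_\lambda$ meets the special lines only at base points. The linear part of its equation is a nonzero multiple of $y-z$ at $P_1$, and of $x-\lambda(y-z)$ at $Q_1$. By cyclic symmetry, $\Gamma_\lambda$ is smooth at all base points. Away from the special lines, the equation $d\lambda=0$ is equivalent to
\[
x^2=yz,\qquad y^2=xz,\qquad z^2=xy .
\]
This forces $x^3=y^3=z^3$, so there are only finitely many critical points. The first claim follows.

A cubic which is reducible or nonreduced contains a line $L$. If $L\subset\Gamma_\lambda$, then $L$ is not special, and meets each of the three lines of $\Gamma_\infty$ at a base point. Hence $L$ contains one of $P_i,Q_i$ for each $i=1,2,3$. Two of the $P_i$ span a special line. The points $P_1,Q_2,Q_3$ are not collinear, and the same holds after permuting the indices. Finally, the coordinates of $Q_1,Q_2,Q_3$ form a matrix of determinant $2\neq 0$. So no such line exists.
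\end{proof}

\subsection{Proof of Proposition \ref{prop:tau}}
Let $\Gamma$ be the generic member of the pencil. By Lemma \ref{lem:members}, this is a smooth cubic over $k(\lambda)$, and its function field is $k(r,s)$. Let $\tau$ be the translation of $\Gamma$ by the class of $Q_1-P_1$. It defines an automorphism of $k(r,s)$ fixing $\lambda$.

Set $G:=rs-\lambda q$, and let $G_r,G_s$ be its partial derivatives with $\lambda$ held constant. The regular differential $dr/G_s$ on $\Gamma$ is invariant under translations. On the plane one has $q\,d\lambda=G_r\,dr+G_s\,ds$, so that
\[
\frac{dr}{G_s}\wedge d\lambda=\frac{dr\wedge ds}{q}.
\]
Hence $\tau$ preserves this two-form, and $\tau^*\sigma=\sigma$ by \eqref{eq:rs}.

It remains to show that $Q_1-P_1$ is not torsion. Suppose that $\phi\in k(r,s)^*$ has divisor $m(Q_1-P_1)$ on $\Gamma$. An irreducible plane curve on which $\lambda$ is nonconstant defines a closed point of $\Gamma$ different from the base points. Thus the divisor of $\phi$ on $\PP^2$ is supported on members of the pencil. By Lemma \ref{lem:members}, after multiplying $\phi$ by a rational function of $\lambda$, we may assume that this divisor is supported on the special lines. Up to a scalar, we then have
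\[
\phi=\ell_1^{n_1}\cdots\ell_6^{n_6}\qquad\text{with } n_1+\dots+n_6=0,
\]
where the $\ell_j$ are the equations of the special lines. Each special line contains exactly one of the points $Q_i$, and is transverse to $\Gamma$ there. So the orders of $\phi$ at $Q_1,Q_2,Q_3\in\Gamma$ add up to $\sum_j n_j=0$. They also add up to $m$, hence $m=0$. \hfill$\square$

\section{Seven points on a line and two points on a quadric}\label{sec:cover}

In this section we prove Theorem \ref{thm:psaut}. The first six marked points of $(0,1,\infty,b_1,b_2,b_3,c)$ are the poles and zeros of the rational function of degree three
\[
R:=B/f .
\]
The fiber of $R$ through the seventh point $c$ contains two further points $u_1,u_2$. We will record their positions with respect to both triples $(0,1,\infty)$ and $(b_1,b_2,b_3)$.

Let $T$ be the space of tuples $(b_1,b_2,b_3,u_1,u_2)$ of pairwise distinct points of $\PP^1$ with $u_1,u_2\notin\{0,1,\infty\}$. Let $g$ be the M\"obius transformation sending $(b_1,b_2,b_3)$ to $(0,1,\infty)$, and let $y(x):=(x-u_1)/(x-u_2)$. Define
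\[
v_1:=g(u_2),\qquad v_2:=g(u_1),\qquad w:=y(b_3).
\]
The exchange of indices in the definition of $v_1,v_2$ is intended. Comparing values at $u_1,u_2,b_3$ gives $y=w\,(g-v_2)/(g-v_1)$, and hence
\begin{equation}\label{eq:yb}
y(b_1)=w\,\frac{v_2}{v_1},\qquad y(b_2)=w\,\frac{1-v_2}{1-v_1},\qquad y(b_3)=w .
\end{equation}
These formulas recover the $b_j$. Thus $(u_1,v_1,u_2,v_2,w)$ identifies $T$ with the open subset of $\mathbb{A}^5$ where $u_i,v_i\notin\{0,1\}$, $u_1\neq u_2$, $v_1\neq v_2$, and $w\neq 0$. Set
\[
h_i:=h(u_i,v_i),\qquad \Psi:=w^3\,\frac{h_2}{h_1},\qquad N:=\{\Psi=1\}\subset T .
\]
As $h_1/h_2$ is not a cube in $k(u_1,v_1,u_2,v_2)$, the hypersurface $N$ is integral, of degree three over $(\PP^1\times\PP^1)^2$. It is preserved by the involution $\epsilon$ which fixes the $b_j$ and exchanges $u_1$ and $u_2$. In the new coordinates,
\begin{equation}\label{eq:epsilon}
\epsilon(u_1,v_1,u_2,v_2,w)=(u_2,v_2,u_1,v_1,w^{-1}).
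\end{equation}

\begin{lemma}\label{lem:double}
On a dense open subset of $N$, the points $u_1,u_2$ lie in the same fiber of $R$. Taking $c$ to be the third point of this fiber defines a dominant rational map $\pi\colon N\dashrightarrow\M_{0,7}$, which identifies $k(\M_{0,7})$ with the fixed field $k(N)^\epsilon$.
\end{lemma}

\begin{proof}
By \eqref{eq:yb}, each condition $b_j\in\{0,1,\infty\}$ expresses $w$ as a rational function of the $u_i,v_i$. Hence none of them holds identically on $N$, and we may restrict to the locus where $b_j\notin\{0,1,\infty\}$ for all $j$. There one has
\[
g(x)=\frac{(b_2-b_3)(x-b_1)}{(b_2-b_1)(x-b_3)},\qquad
g(x)-1=\frac{(b_1-b_3)(x-b_2)}{(b_2-b_1)(x-b_3)},
\]
so that
\begin{equation}\label{eq:fg}
f(g(x))=\frac{(b_1-b_3)(b_2-b_3)}{(b_1-b_2)^2}\cdot\frac{B(x)}{(x-b_3)^3}.
\end{equation}
Evaluating at $u_1$ and $u_2$ gives $w^3f(v_2)/f(v_1)=B(u_1)/B(u_2)$. Equivalently, as rational functions on $T$,
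\begin{equation}\label{eq:Psi}
\Psi=R(u_1)/R(u_2).
\end{equation}
On $N$, let $\mu:=R(u_1)=R(u_2)\neq 0$, and define $c$ by
\begin{equation}\label{eq:C}
C(x):=B(x)-\mu f(x)=(x-u_1)(x-u_2)(x-c).
\end{equation}
Since $B$ and $f$ are coprime, $c$ is a root of neither. So $\pi$ is well defined, and it is invariant under $\epsilon$.

The function $R$ has simple zeros, hence is separable, and its general fiber consists of three distinct points. Therefore $\pi$ is dominant. Since $\mu=R(c)$, the field $k(N)$ is generated over $k(\M_{0,7})$ by the two roots of the quadratic polynomial $C(x)/(x-c)$. As $\epsilon$ exchanges them, the extension is Galois with group $\{1,\epsilon\}$.
\end{proof}

We have obtained a correspondence
\[
\begin{tikzcd}
 & N \arrow[dashed]{dl}[swap]{\pi} \arrow{dr}{\rho} \\
\Mb_{0,7} && (\PP^1\times\PP^1)^2,
\end{tikzcd}
\]
where $\pi$ has degree two, and $\rho=((u_1,v_1),(u_2,v_2))$ has degree three. To compare forms on the two sides, consider on $T$
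\[
\xi:=du_1\wedge dv_1\wedge du_2\wedge dv_2\wedge\frac{dw}{w}.
\]
Let $\theta$ be the Poincar\'e residue of $\xi/(\Psi-1)$ along $N$. That is, $\theta$ is the restriction to $N$ of any four-form $\widetilde\theta$, regular at the generic point of $N$, such that $\xi=\widetilde\theta\wedge d\Psi$. Using $\theta$ allows us to include characteristic $3$, where $\rho$ is inseparable.

\begin{proposition}\label{prop:forms}
As rational tricanonical forms on $N$, one has
\[
\pi^*\Omega=\pm\,\frac{\theta^{\otimes 3}}{h_1^2\,h_2^2}.
\]
If $\mathrm{char}\,k\neq 3$, the right-hand side equals $\pm\frac{1}{27}\,\rho^*(\sigma\boxtimes\sigma)$.
\end{proposition}

We postpone the computation, and first derive Theorem \ref{thm:psaut}.

\begin{proof}[Proof of Theorem \ref{thm:psaut}]
Let $\tau$ be as in Proposition \ref{prop:tau}, and set
\[
\chi:=\frac{\tau^*(u-v)}{u-v}.
\]
Since $\tau$ fixes $\lambda$, one has $\tau^*h=\chi^3h$. Writing $p_i=(u_i,v_i)$, define a birational automorphism of $T$ by
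\[
\widetilde\Phi(p_1,p_2,w):=\left(\tau(p_1),\,\tau(p_2),\,w\,\frac{\chi(p_1)}{\chi(p_2)}\right).
\]
It fixes $\Psi$, and commutes with $\epsilon$ by \eqref{eq:epsilon}. It changes $dw/w$ by a combination of the $du_i$ and $dv_i$. As $\tau^*\sigma=\sigma$, it therefore preserves $\xi^{\otimes 3}/(h_1h_2)^2$.

Since $N$ dominates $(\PP^1\times\PP^1)^2$, the map $\widetilde\Phi$ is a local isomorphism at the generic point of $N$. Thus it restricts to a birational automorphism of $N$ which preserves $\theta^{\otimes 3}/(h_1h_2)^2$. This restriction has infinite order, because it covers $\tau\times\tau$.

By Lemma \ref{lem:double}, it descends to a birational automorphism $\Phi$ of $\Mb_{0,7}$. If $\Phi^m$ were the identity, then $\widetilde\Phi^m|_N$ would lie in $\{1,\epsilon\}$. Hence $\Phi$ has infinite order as well. Since $\pi$ is separable, Proposition \ref{prop:forms} gives $\Phi^*\Omega=\Omega$. By Lemma \ref{lem:terminal}, $\Phi$ is a pseudo-automorphism.
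\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:forms}]
The last sentence of the statement holds because $w\,\partial\Psi/\partial w=3$ on $N$. For the main identity, we express $\theta$ in terms of $db\wedge dc$. Set
\[
F_u:=f(u_1)f(u_2),\qquad F_v:=f(v_1)f(v_2),
\]
so that $h_1h_2=F_uF_v$.

First, we rewrite $\xi$ in the coordinates $(b_1,b_2,b_3,u_1,u_2)$. The form $db/V$ is invariant when one M\"obius transformation is applied to all three $b_j$. Modulo $du_1$ and $du_2$, we may therefore compute it after replacing $b_j$ by $y(b_j)$. By \eqref{eq:yb}, these three values are $wr$, $ws$, and $w$, where $r=v_2/v_1$ and $s=(1-v_2)/(1-v_1)$. The first identity in \eqref{eq:rs}, with $(u,v)=(v_1,v_2)$, gives
\[
\frac{db}{V}\equiv\frac{dr\wedge ds}{(r-s)(r-1)(s-1)}\wedge\frac{dw}{w}
=-\frac{dv_1\wedge dv_2}{(v_1-v_2)^2}\wedge\frac{dw}{w}.
\]
Consequently,
\begin{equation}\label{eq:xi}
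\xi=\pm\frac{(v_1-v_2)^2}{V}\,db\wedge du_1\wedge du_2 .
\end{equation}

Next, we take the residue. On $N$, equation \eqref{eq:C} reads $R-\mu=C/f$. Hence $R'(x)=C'(x)/f(x)$ for $x\in\{u_1,u_2,c\}$, and these derivatives are nonzero at a general point of $N$. By \eqref{eq:Psi}, in the coordinates $(b_1,b_2,b_3,u_1,u_2)$ one has
\[
\frac{\partial\Psi}{\partial u_2}\bigg|_N=-\frac{C'(u_2)}{\mu f(u_2)} .
\]
Together with \eqref{eq:xi}, this yields
\[
\theta=\pm\frac{\mu f(u_2)\,(v_1-v_2)^2}{V\,C'(u_2)}\;db\wedge du_1 .
\]
Differentiating $R(u_1)=R(c)$ on $N$ and taking the wedge product with $db$, we find
\[
\frac{C'(u_1)}{f(u_1)}\,db\wedge du_1=\frac{C'(c)}{f(c)}\,db\wedge dc .
\]
Since $C'(u_1)C'(u_2)=-(u_1-u_2)^2\,C'(c)$, it follows that
\begin{equation}\label{eq:theta}
\theta=\pm\frac{\mu F_u}{V f(c)}\left(\frac{v_1-v_2}{u_1-u_2}\right)^2 db\wedge dc .
\end{equation}

Finally, we eliminate the difference quotient. The formula for $g$ gives
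\[
\frac{v_1-v_2}{u_1-u_2}=\frac{(b_1-b_3)(b_2-b_3)}{(b_1-b_2)(u_1-b_3)(u_2-b_3)} .
\]
Cubing and comparing with \eqref{eq:fg}, we get
\[
\left(\frac{v_1-v_2}{u_1-u_2}\right)^3=\frac{VF_v}{B(u_1)B(u_2)}=\frac{VF_v}{\mu^2F_u}.
\]
Substituting into the cube of \eqref{eq:theta} gives
\[
\frac{\theta^{\otimes 3}}{F_u^2F_v^2}=\pm\frac{(db\wedge dc)^{\otimes 3}}{\mu\,V f(c)^3F_u}.
\]
On the other hand, \eqref{eq:C} implies $B(c)=\mu f(c)$ and
\[
f(b_1)f(b_2)f(b_3)=B(0)B(1)=C(0)C(1)=f(c)\,F_u .
\]
So the denominator in \eqref{eq:Omega} is also $\mu\,Vf(c)^3F_u$, and the proof is complete.
\end{proof}

\section{Extremality and rigidity of the translated boundary divisors}\label{sec:extremal}

We now prove Theorem \ref{thm:extremal}. A prime divisor swept out by irreducible curves of a fixed class meeting it negatively is rigid and extremal \cite[Lemma 4.1]{CC}. We need this criterion in a form which can be transported by pseudo-automorphisms.

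Let $Z$ be a smooth projective variety, and let $N^1(Z)$ be its space of real divisor classes modulo numerical equivalence. We say that a linear form $\ell$ on $N^1(Z)$ \textit{isolates} a prime divisor $D$ if $\ell(D)<0$, while $\ell(D')\geq0$ for every prime divisor $D'\neq D$.

\begin{lemma}\label{lem:isolate}
If $\ell$ isolates $D$, then $D$ is rigid and spans an extremal ray of $\Eff(Z)$.
\end{lemma}

\begin{proof}
For $E\in N^1(Z)$, set $a(E):=\max\{0,\ell(E)/\ell(D)\}$. An effective divisor $E$ contains $D$ with multiplicity at least $a(E)$. If $E\equiv mD$, then $E-mD$ is effective and numerically trivial, hence zero. This proves rigidity.

By continuity, $E-a(E)D$ is pseudo-effective for every $E\in\Eff(Z)$. Suppose that $D\equiv E_1+E_2$ with $E_1,E_2\in\Eff(Z)$, and write $a_i:=a(E_i)$. Then $a_1+a_2\geq 1$, and
\[
(E_1-a_1D)+(E_2-a_2D)+(a_1+a_2-1)D\equiv 0 .
\]
All three summands are pseudo-effective, and $\Eff(Z)$ contains no line. Hence $E_i\equiv a_iD$ for $i=1,2$.
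\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extremal}]
We begin with $n=7$. Let $\Phi$ be the pseudo-automorphism constructed in \S\ref{sec:cover}. It permutes the prime divisors of $\Mb_{0,7}$ and preserves linear equivalence. Thus it acts by a linear automorphism on $N^1(\Mb_{0,7})=\mathrm{Pic}(\Mb_{0,7})\otimes\RR$.

We claim that some boundary divisor has an infinite orbit under $\Phi$. Otherwise, a power $\Phi^m$ with $m>0$ fixes every boundary divisor. Let $x$ be one of the coordinates $b_1,b_2,b_3,c$. The divisors of $x$ and $x-1$ are supported on the boundary, so $\Phi^m$ multiplies these two functions by constants $a$ and $a'$. The equality $ax-1=a'(x-1)$ forces $a=1$. Then $\Phi^m$ is the identity, a contradiction.

Let $\delta$ be a boundary divisor with infinite orbit, and set $D_j:=\Phi^j_*\delta$ for $j\in\mathbb{Z}$. By Lemma \ref{lem:terminal}, $\delta$ is not a component of $\Delta_2$, hence $\delta\cong\Mb_{0,4}\times\Mb_{0,5}$. The curves $F=\Mb_{0,4}\times\{\mathrm{pt}\}$ cover $\delta$ and satisfy $F\cdot\delta=-1$. Indeed, after relabeling the marked points, $\delta$ is the exceptional divisor over a plane $\Lambda_I$, and a general $F$ is a fiber of the blow-up. Intersection with $F$ therefore isolates $\delta$, and the linear form
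\[
E\longmapsto F\cdot\Phi^{-j}_*E
\]
isolates $D_j$. By Lemma \ref{lem:isolate}, each $D_j$ is rigid and extremal. Distinct rigid prime divisors cannot have proportional classes, so the rays spanned by the $D_j$ are distinct.

\smallskip

Now let $n>7$, and let $p\colon\Mb_{0,n}\to\Mb_{0,7}$ be a forgetful morphism. Fix a very ample class $H$ on $\Mb_{0,n}$, and consider the linear map
\begin{equation}\label{eq:beta}
\beta\colon N^1(\Mb_{0,n})\longrightarrow N^1(\Mb_{0,7}),\qquad
E\longmapsto p_*\left(E\cdot H^{n-7}\right).
\end{equation}
By the projection formula, $\beta\circ p^*$ is a positive multiple of the identity.

All but finitely many $D_j$ meet $\M_{0,7}$. Let $D$ be one of these, isolated by $\ell$. Since $p$ is flat and has irreducible fibers over $\M_{0,7}$, the set $\widetilde D:=p^{-1}(D)$ is irreducible. We regard it as a prime divisor. The class $\beta(\widetilde D)$ is a positive multiple of $D$, so $\ell(\beta(\widetilde D))<0$.

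Let $E\neq\widetilde D$ be another prime divisor. The intersection of $E$ with $n-7$ general members of $|H|$ has no component in $\widetilde D$. Thus $\beta(E)$ is represented by an effective divisor not containing $D$, and $\ell(\beta(E))\geq 0$. We conclude that $\ell\circ\beta$ isolates $\widetilde D$, and Lemma \ref{lem:isolate} applies as before.
\end{proof}

\section{The Hilbert square of a K3 surface}\label{sec:K3}

In this last section we take $k=\CC$, and prove Theorem \ref{thm:K3} and Corollary \ref{cor:uncountable}.

The triple cover \eqref{eq:K3} is branched along the six lines $u,v\in\{0,1,\infty\}$, which form a divisor of bidegree $(3,3)$. It has nine singular points of type $A_2$, trivial canonical class, and irregularity zero. Its minimal resolution $X$ is thus a K3 surface, with nowhere vanishing two-form
\[
\alpha:=\frac{du\wedge dv}{z^2},\qquad \alpha^{\otimes 3}=\sigma .
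\]
The two rulings and the eighteen exceptional curves have independent classes, each fixed by $\boldsymbol{\mu}_3$. Hence $N^1(X)$ has the maximal dimension $20$, and $\boldsymbol{\mu}_3$ acts trivially on it.

\begin{proof}[Proof of Theorem \ref{thm:K3}]
Let $(u_i,v_i,z_i)$ be the coordinates on the two factors of $X\times X$. Setting $w=z_1/z_2$ identifies $\CC(N)$ with the field of invariants of the diagonal action of $\boldsymbol{\mu}_3$ on $\CC(X\times X)$. By \eqref{eq:epsilon}, the exchange of the factors induces $\epsilon$. So Lemma \ref{lem:double} gives
\[
\CC(\M_{0,7})=\CC(X\times X)^{\boldsymbol{\mu}_3\times S_2}=\CC\left(X^{[2]}/\boldsymbol{\mu}_3\right).
\]

The form $\alpha\boxtimes\alpha$ descends to a nowhere vanishing four-form on $X^{[2]}$, a constant multiple of the square of the symplectic form \cite{Bea}. By Proposition \ref{prop:forms}, the pullback of $\Omega$ to $X^{[2]}$ is a nonzero constant multiple of its cube.

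The fixed locus of $\boldsymbol{\mu}_3$ on $X^{[2]}$ contains no divisor. Indeed, a reduced fixed subscheme consists of two fixed points of $X$, and the irreducible divisor of nonreduced subschemes maps equivariantly onto $X$. Hence the quotient map is \'etale in codimension one, and $\Omega$ has order zero along every prime divisor of $X^{[2]}/\boldsymbol{\mu}_3$. By Lemma \ref{lem:terminal}, none of these divisors is contracted on $\Mb_{0,7}$.
\end{proof}

The next lemma is a standard application of hyperbolic geometry to automorphisms of surfaces, compare \cite{Vin,Tot}.

\begin{lemma}\label{lem:K3cone}
The cone $\Eff(X)$ has uncountably many extremal rays.
\end{lemma}

\begin{proof}
The function $t:=z/(u-v)$ satisfies $t^3=\lambda$, and generates $\CC(X)$ over $\CC(u,v)$. By Lemma \ref{lem:members}, its generic fiber has genus one. The corresponding pencil has no base points: on a resolution of its indeterminacy, the canonical divisor is effective with support the exceptional locus, and has degree zero on a general fiber by adjunction. So the fiber class $e\in N^1(X)$ is nef and isotropic.

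The map $\tau$ from Proposition \ref{prop:tau} lifts to a birational automorphism of $X$ of infinite order fixing $t$. The lift is regular, since $X$ is a K3 surface, and it fixes $e$. The group $\mathrm{Aut}(X)$ acts on $N^1(X)$ with finite kernel \cite[Ch.~15]{Huy}, and its image is a discrete group of isometries of the associated hyperbolic space. An element of infinite order of this group fixing a nonzero isotropic vector is parabolic. Thus $\tau$ acts as a parabolic isometry with fixed ray $\RR_{\geq0}\,e$.

Conjugating by the automorphism $(u,v,z)\mapsto(u,1-v,z)$ gives a second parabolic isometry. It fixes the fiber class $e'$ of $t':=z/(u+v-1)$. The ratio $t/t'=(u+v-1)/(u-v)$ has rational fibers on $\PP^1\times\PP^1$, so it is nonconstant on a general fiber of $\lambda$. Therefore the two fibrations are distinct, and $e\cdot e'>0$.

A discrete group containing two parabolic isometries with distinct fixed points is nonelementary, and its limit set is uncountable \cite[Ch.~12]{Rat}. Here the limit set consists of isotropic rays which are limits of ample rays. We obtain uncountably many nef isotropic rays containing no nonzero rational class.

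Let $\gamma$ span such a ray, and suppose that $\gamma=E_1+E_2$ with $E_i\in\Eff(X)$. By Zariski decomposition, $E_i=A_i+Z_i$ with $A_i$ nef and $Z_i$ an effective $\RR$-divisor. Since $\gamma$ is nef and $\gamma^2=0$, it is orthogonal to each $A_i$ and to every component of each $Z_i$. The Hodge index theorem shows that the $A_i$ are multiples of $\gamma$. Hence so is $Z_1+Z_2$.

If $Z_1+Z_2\neq0$, its components span a rational subspace $W$ with $\gamma\in W\subset\gamma^\perp$. The intersection form on $\gamma^\perp$ is negative semidefinite with radical $\RR\gamma$. So $\RR\gamma$ is also the radical of $W$, and is rational, a contradiction. Thus $Z_1=Z_2=0$, and $\gamma$ is extremal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:uncountable}]
Consider the $\mathbb{Q}$-factorial projective variety
\[
Y:=(X\times X)/(\boldsymbol{\mu}_3\times S_2).
\]
Since $H^1(X,\mathcal{O}_X)=0$, pullback identifies $N^1(Y)$ with the space of classes $\mathrm{pr}_1^*E+\mathrm{pr}_2^*E$, where $E\in N^1(X)$. Such a class is pseudo-effective if $E$ is, and the converse follows by restricting effective divisors to a general fiber of $\mathrm{pr}_2$. Hence $\Eff(Y)\cong\Eff(X)$.

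Composing the map of Theorem \ref{thm:K3} with the Hilbert--Chow morphism gives a birational map $\psi\colon\Mb_{0,7}\dashrightarrow Y$ whose inverse contracts no divisor. The linear maps $\psi_*$ and $\psi^*$ preserve effective classes, and $\psi_*\psi^*$ is the identity. Thus $\psi_*$ maps $\Eff(\Mb_{0,7})$ onto $\Eff(Y)$. For the same reason, the map $\beta$ from \eqref{eq:beta} sends $\Eff(\Mb_{0,n})$ onto $\Eff(\Mb_{0,7})$. For each $n\geq 7$, we obtain a linear surjection of cones
\[
\Eff(\Mb_{0,n})\longrightarrow\Eff(X).
\]

The preimage of an extremal ray of the target is a face of the source. This face is generated by extremal rays, and at least one of them maps onto the given ray. By Lemma \ref{lem:K3cone}, the cone $\Eff(\Mb_{0,n})$ has uncountably many extremal rays. An extremal ray containing a nonzero effective class is spanned by a prime divisor, and there are only countably many classes of prime divisors. Hence the effective cone is not closed.
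\end{proof}

\end{document}
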